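# Generic uniqueness in the inverse spectral problems for multidimensional periodic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every lattice in every dimension $d\ge2$, we prove that a generic smooth real periodic potential is determined by its Floquet spectrum, up to translations and the reflection $x\to-x$. For almost every lattice the periodic eigenvalues alone suffice. For $d=3$ and every lattice, the complex Fermi variety at a single energy suffices. The exceptional potentials form a set of infinite codimension. The Floquet and Fermi statements also hold almost surely for Gaussian potentials.

**Mathematics Subject Classification (2020):** 35R30 (primary); 35J10, 58J53 (secondary).

## 1. Introduction

A typical periodic potential on the line belongs to an infinite-dimensional torus of isospectral potentials. Since the work of Eskin, Ralston and Trubowitz [ERT1], [ERT2], a typical potential in dimension $d\ge2$ has been expected to be isospectral only to its translates and their reflections. We prove this by the scheme

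$$\text{spectral data}\ \to\ \{J_p\}\ \to\ \big\{|\hat v(a)|,\ \operatorname{Re}[\hat v(a-b)\hat v(b)\overline{\hat v(a)}]\big\}\ \to\ v,\tag{$*$}$$

where the $J_p$ are cubic invariants which appear at large complex momenta.

*1.1. Inverse spectral problems.* Let $\Gamma\subset\mathbb R^d$, $d\ge2$, be a lattice, and let $L=\{q:\ q\cdot\Gamma\subset2\pi\mathbb Z\}$. All potentials are real and $\Gamma$-periodic. We consider

$$H(k)=(-i\nabla+k)^2+v\ \text{ on }\mathbb R^d/\Gamma,\qquad v(x)=\sum_{q\in L}\hat v(q)e^{iq\cdot x},\tag{1.1}$$

and the Fermi variety

$$F_E(v)=\{k\in\mathbb C^d:\ H(k)-E\text{ is not invertible}\}.\tag{1.2}$$

Spectra are counted with multiplicity. The following condition of [ERT1] holds for almost every lattice:

$$\gamma,\gamma'\in\Gamma,\quad|\gamma|=|\gamma'|\quad\Longrightarrow\quad\gamma'=\pm\gamma.\tag{1.3}$$

**Problem 1.1.**

(a) Given the spectrum of $H(0)$, where (1.3) holds, find $v$.

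(b) Given the spectra of $H(k)$ for all $k\in\mathbb R^d$ (the Floquet spectrum), find $v$.

(c) Given $F_E(v)$ for one $E\in\mathbb C$, where $d=3$, find $v$.

None of these data distinguishes $v$ from

$$w(x)=v(\pm x+x_0).\tag{1.4}$$

**Remark 1.1.** Some potentials must be excluded. If $v$ depends on one variable, then Hill isospectral deformations preserve all three sets of data. Problem 1.1c is not posed for $d=2$, where the flows of [VN] preserve a Fermi curve.

**Remark 1.2.** Under (1.3), real analytic potentials with the same periodic spectrum have the same Floquet spectrum [ERT1]. For $d=2$, rigidity was proved in [ERT2] for a $C^\infty$-dense family of special analytic potentials, and this family was enlarged in [W]. For $d=3$, a dense class of special potentials was reconstructed from the Floquet spectrum in [Ve]. These are the closest earlier results. Separable potentials were studied in [GK] and, for Problem 1.1c, in [BKT].

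**Remark 1.3.** To our knowledge, earlier work gives no uniqueness theorem for a residual set of potentials in arbitrary dimension or for a set of full measure, and no generic uniqueness theorem for Problem 1.1c.

*1.2. Complex momenta beyond the Born approximation.* R. G. Novikov [No] reconstructs a decaying potential on $\mathbb R^3$ from its Faddeev amplitude at $|\operatorname{Im}k|=\rho$. The Born approximation has error $O(\rho^{-1})$ however smooth the potential is. His idea is to retain the quadratic interaction of frequencies, restrict it to a bounded range, and estimate the discarded part by the decay of $\hat v$.

For Problem 1.1c we use the same family of complex momenta. Here the leading term describes each line of frequencies separately, and the relative phases of different lines are lost. The quadratic interaction gives the invariants $J_p$, which couple the lines; for Problems 1.1a and 1.1b they come from heat and wave traces. We restrict $J_p$ to three neighbouring high frequencies and estimate the rest by a decay bound valid on the whole isospectral set. The $\bar\partial$-equation of [No] itself is not needed.

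*1.3. Final remarks.* Several other ingredients are known. The reduction to Hill operators is due to [ERT1] and, at fixed energy, to [BKT]. At real high energies, invariants of the type (7.3) and related cubic invariants occur in [ERT2], [Ve]. Reading triple phases from the interaction of three beams is an idea from crystallography [P]. For discrete analogues of Problem 1.1 see [GKT], [Li], [BFL], and for a survey see [Ku].

We do not describe all exceptional potentials. Our criterion does not address analytic potentials, and we do not treat a single Fermi variety for $d\ge4$.

## 2. Main new results

We fix the following exponents, which are far from optimal:

$$B=2d+2,\qquad A=6B+2,\qquad s=2A+6.$$

For potentials $v,w$ in the Sobolev space $H^s(\mathbb R^d/\Gamma)$, we write $w\sim v$ if at least one of the following holds:

(a) $\Gamma$ satisfies (1.3), $v,w\in C^\infty$, and their periodic spectra coincide;

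(b) their Floquet spectra coincide;

(c) $d=3$ and $F_E(w)=F_E(v)$ for some $E\in\mathbb C$.

We call $v$ *rigid* if every $w\sim v$ has the form (1.4). The potential $w$ is not assumed to be generic or close to $v$.

**Theorem 2.1.** *Let $d\ge2$, let $\Gamma$ be any lattice, and let $K$ be a countable union of compact subsets of $C^\infty(\mathbb R^d/\Gamma;\mathbb R)$. Then for all $u$ in a dense $G_\delta$ subset of this space, every potential in $u+K$ is rigid.*

Thus any finite-parameter family can be moved off the set of non-rigid potentials by an arbitrarily small shift. This is what we mean by infinite codimension. Taking $K=\{0\}$ gives the following.

**Corollary 2.1.** *For a residual set of smooth potentials, each of Problems 1.1a, 1.1b, 1.1c has a unique smooth solution up to (1.4).*

Let $\xi_q$, $q\in L\setminus0$, be standard complex Gaussian variables, independent apart from the relation $\xi_{-q}=\bar\xi_q$.

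**Theorem 2.2.** *Let $d\ge2$, let $\Gamma$ be any lattice, and let $\mu\ge s+d$. With probability one, all the potentials*

$$v=v_0+\sum_{q\ne0}|q|^{-\mu}\xi_qe^{iq\cdot x},\qquad v_0\in C^\infty(\mathbb R^d/\Gamma;\mathbb R),\tag{2.1}$$

*are rigid.*

The potentials (2.1) have finite smoothness, so Theorem 2.2 concerns Problems 1.1b and 1.1c.

The proofs have three parts.

1. The data determine the $J_p$ and give bounds for $\hat w$ on each line (Section 4).
2. A potential is rigid if every finite pattern occurs, up to scale, among its high Fourier coefficients, with a separation condition for three-point patterns (Section 5).
3. The potentials of Theorems 2.1 and 2.2 have this property (Section 6).

## 3. Background results

We write $\langle\cdot\rangle$ for the mean over a period.

*3.1. Heat and wave traces.* For real $k$ and $\tau>0$, the Feynman–Kac formula gives

$$\operatorname{tr}e^{-\tau H(k)}=\frac{\operatorname{vol}(\mathbb R^d/\Gamma)}{(4\pi\tau)^{d/2}}\sum_{\gamma\in\Gamma}e^{ik\cdot\gamma-|\gamma|^2/4\tau}\,\Theta_v(\tau,\gamma),\tag{3.1}$$

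$$\Theta_v(\tau,\gamma)=\Big\langle\mathbb E\exp\Big(-\tau\int_0^1v(x+t\gamma+\sqrt{2\tau}\,\mathbf b_t)\,dt\Big)\Big\rangle,$$

where $\mathbf b$ is the standard Brownian bridge. Expanding the exponential and taking the Gaussian expectation, we get

$$\Theta_v=\sum_{m\ge0}\frac{(-\tau)^m}{m!}\sum_{q_1+\dots+q_m=0}\ \prod_j\hat v(q_j)\int_{[0,1]^m}\exp\Big(i\sum_jt_j\,q_j\cdot\gamma+\tau\sum_{j<l}q_j\cdot q_l\,G(t_j-t_l)\Big)dt,\tag{3.2}$$

where $G(t)=|t|(1-|t|)$. The integrand has modulus at most $1$.

Let $a_j(\gamma)$ be the Taylor coefficients of $\Theta_v$ at $\tau=0$. They are even in $\gamma$. For smooth $v$ they are, up to nonzero universal factors, the means of the Hadamard coefficients at $(x,x+\gamma)$. The singularity of $\operatorname{tr}\cos(t\sqrt{H(0)})$ at $t=\ell$ determines $\sum_{|\gamma|=\ell}a_j(\gamma)$ for every $j$; see [ERT1] and [H, Section 17.4]. Under (1.3), the periodic spectrum therefore determines every $a_j(\gamma)$.

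*3.2. Hill operators.* Let $Y$ be real and $2\pi$-periodic, with $\langle Y\rangle=0$. The heat coefficients of $-d^2/dt^2+Y$ of order $r+2\ge2$ are nonzero multiples of the KdV integrals

$$I_r(Y)=\big\langle(Y^{(r)})^2+P_r(Y)\big\rangle,\qquad I_0=\langle Y^2\rangle,\quad I_1=\langle Y'^2+2Y^3\rangle.\tag{3.3}$$

Each monomial of $P_r$ has $j\ge3$ factors $Y^{(l)}$, with $l<r$, and $2r+4-2j$ derivatives in total.

The spectrum at any one real quasimomentum determines the Hill discriminant. If two real potentials have the same discriminant and one belongs to $H^r$, then so does the other, and their integrals $I_0,\dots,I_r$ coincide. For these facts see [MM], [MO], [KP].

## 4. Invariants determined by the data

A vector $p\in L\setminus0$ is *primitive* if $L\cap\mathbb Rp=\mathbb Zp$. For such $p$ put

$$v_p(x)=\sum_{n\in\mathbb Z}\hat v(np)e^{inp\cdot x},\qquad\|v\|_{p,r}^2=\sum_{n\ge1}n^{2r}|\hat v(np)|^2,\qquad d_p(q)=\operatorname{dist}(q,\mathbb Rp).$$

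Nondegenerate lattice parallelograms have area bounded below, so

$$d_p(q)\ge c/|p|\quad\text{for }q\in L\setminus\mathbb Rp.\tag{4.1}$$

In cases (a), (b) let $Q_p(q)=d_p(q)^2$. In case (c) let $Q_p(q)=(\zeta_p\cdot q)^2$, where $\zeta_p=e_1+ie_2$ and $e_1,e_2$ is any orthonormal basis of $p^\perp$. In all cases $|Q_p|=d_p^2$. Define

$$J_p(v)=\sum_{n\ge1}\ \sum_{q\in L\setminus\mathbb Rp}\frac{q\cdot(np-q)}{Q_p(q)}\operatorname{Re}\big[\hat v(q)\,\hat v(np-q)\,\overline{\hat v(np)}\big].\tag{4.2}$$

The series converges absolutely, and its terms are symmetric under $q\leftrightarrow np-q$.

**Lemma 4.1.** *Let $w\sim v$. Then $\langle w\rangle=\langle v\rangle$, and $J_p(w)=J_p(v)$ for every primitive $p$.*

**Lemma 4.2.** *Let $w\sim v$, let $p$ be primitive, and let $r\ge1$ be an integer. Then*

$$\|w\|_{p,0}=\|v\|_{p,0},\qquad\|w\|_{p,r}\le C\|v\|_{p,r},\tag{4.3}$$

$$\sum_{n\ge2}(n^2-1)|\hat w(np)|^2\le\sum_{n\ge2}(n^2-1)|\hat v(np)|^2+C\|v\|_{p,1}^3,\tag{4.4}$$

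*where $C$ depends only on $r$, $\Gamma$ and an upper bound for $\|v\|_{L^2}$.*

These lemmas are proved in Section 7.

For $q\ne0$ put $M(q)=\sup_{w\sim v}|\hat w(q)|$. In particular $M\ge|\hat v|$. Since $\|v\|_{p,r}\le|p|^{-r}\|v\|_{H^r}$, estimate (4.3) gives

$$M(q)\le C|q|^{-r}\|v\|_{H^r}.\tag{4.5}$$

## 5. Finding $v$ from the invariants

For each three-point set $S=\{0,a,b\}\subset L$, fix a unit vector $\omega=\omega_S$ which is neither parallel nor orthogonal to any of $a$, $b$, $a-b$.

**Definition 5.1.** Let $S\subset L$ be finite, let $f:S\to\mathbb C$ satisfy $|f|\le1$, and let $\varepsilon>0$. An *$(S,f,\varepsilon)$-packet* of $v$ is a pair $P\in L$, $\sigma>0$ with $|P|\ge1/\varepsilon$ and

$$|\hat v(P+y)-\sigma f_y|\le\varepsilon\sigma,\qquad y\in S.\tag{5.1}$$

For $S=\{0,a,b\}$, the packet is *isolated* if $\big|P/|P|-\omega\big|\le\varepsilon$ and each $p\in P+S$ is primitive and satisfies

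$$M(np)\le\varepsilon\sigma n^{-A-3},\qquad n\ge2,\tag{5.2}$$

$$M(np-q)\le\varepsilon\sigma\,(n+|q|)^A\,d_p(q)^2.\tag{5.3}$$

Inequality (5.3) is required for all $n\ge1$ and $q\in L\setminus\mathbb Rp$ with $|q|\le|np-q|$, except when $n=1$ and $p-q\in P+S$.

We call $v$ *rich* if it has a packet for all $S,f,\varepsilon$, and an isolated one whenever $S=\{0,a,b\}$.

**Proposition 5.1.** *Every rich potential $v\in H^s$ is rigid.*

*Proof.* Let $w\sim v$.

*Step 1: the truncated equations.* Fix $S=\{0,a,b\}$ and $f$, and take isolated packets with $\varepsilon\to0$. By (4.3), (5.1) and (5.2), for $p\in P+S$ we have

$$M(p)\le C\sigma,\qquad|\hat w(p)|^2=|\hat v(p)|^2+O(\varepsilon^2\sigma^2).$$

Along a subsequence, $\hat w(P+y)/\sigma\to g_y$ with $|g_y|=|f_y|$.

Define $Q_\omega$ in the same way as $Q_p$. In case (c), fix $\zeta_\omega$ and choose $\zeta_p\to\zeta_\omega$. The function $\Omega(q)=q\cdot\omega/Q_\omega(q)$ is odd, is independent of $f$, and is nonzero at $a$, $b$, $a-b$.

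Let $p=P+y$. In (4.2), separate the terms with $n=1$ and $\{q,p-q\}=\{y-y',P+y'\}$, where $y'\in S\setminus\{y\}$. Their weights are $|P|(\Omega(y-y')+o(1))$.

In the other terms we may assume by symmetry that $|q|\le|np-q|$. We also have $|np-q|\le C|P|(n+|q|)$. By (5.2) and (5.3), the sum of these terms, for $v$ or for $w$, has modulus at most

$$C\varepsilon\sigma^2|P|\sum_{n\ge1}\sum_{q\ne0}n^{-A-3}(n+|q|)^{A+1}|q|\,M(q)\le C'\varepsilon\sigma^2|P|.$$

The last inequality uses (4.5) with $r=s$. Divide $J_p(w)=J_p(v)$ by $2\sigma^2|P|$ and pass to the limit:

$$\sum_{y'\in S\setminus\{y\}}\Omega(y-y')\operatorname{Re}\big[\hat w(y-y')g_{y'}\bar g_y-\hat v(y-y')f_{y'}\bar f_y\big]=0,\qquad y\in S.\tag{5.4}$$

Thus for each $f$ there is a $g$ with $|g|=|f|$ which satisfies (5.4). The phases of $g$ are unknown. We eliminate them by choosing $f$ so that the main terms are extremal.

*Step 2: moduli.* Given $a\ne0$, take any $b\ne0,a$. Put $f_0=1$ and $f_b=0$, and choose $|f_a|=1$ with $\hat v(a)\bar f_a=|\hat v(a)|$. Equation (5.4) at $y=a$ gives $|\hat w(a)|\ge|\hat v(a)|$. This holds for all $a\neq0$, so the equality in (4.3) forces

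$$|\hat w(q)|=|\hat v(q)|,\qquad q\in L\setminus 0.\tag{5.5}$$

On $\Sigma=\{q\ne0:\ \hat v(q)\ne0\}$, put $\alpha_q=\hat v(q)/|\hat v(q)|$ and $\beta_q=\hat w(q)/|\hat w(q)|$.

*Step 3: triple products.* We claim that

$$\operatorname{Re}(\beta_{a-b}\beta_b\bar\beta_a)=\operatorname{Re}(\alpha_{a-b}\alpha_b\bar\alpha_a)\quad\text{if }a,\ b,\ a-b\in\Sigma.\tag{5.6}$$

Take $f_0=1$, $f_a=\eta\alpha_a$, $f_b=\pm\eta\alpha_b$, where $0<\eta<1$. After multiplying $g$ by a common phase, we can write

$$g_0=1,\qquad g_a=\eta\beta_ac_a,\qquad g_b=\pm\eta\beta_bc_b,\qquad|c_a|=|c_b|=1.$$

Equation (5.4) at $y=a$ becomes

$$\frac{1-\operatorname{Re}c_a}{\eta}=\pm\frac{\Omega(a-b)\,|\hat v(a-b)|}{\Omega(a)\,|\hat v(a)|}\operatorname{Re}\big[\beta_{a-b}\beta_b\bar\beta_a\,c_b\bar c_a-\alpha_{a-b}\alpha_b\bar\alpha_a\big].\tag{5.7}$$

The right side is bounded, so $c_a\to1$ as $\eta\to0$. The equation at $y=b$ gives $c_b\to1$ in the same way.

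The right side of (5.7) therefore tends to $\pm\lambda D$. Here $D$ is the difference of the two sides of (5.6), and $\lambda\ne0$ does not depend on the sign. The left side of (5.7) is real and nonnegative. Hence both $\lambda D$ and $-\lambda D$ are nonnegative, and $D=0$.

*Step 4: closed polygons.* Let $S$ be any finite set and let $|f|=1$ on $S$. Take packets with $\varepsilon\to0$ and apply (5.6) with $a=P+y$, $b=P+y'$. Passing to a subsequence, we obtain $g$ with $|g|=1$ and

$$\operatorname{Re}(\beta_{y-y'}g_{y'}\bar g_y)=\operatorname{Re}(\alpha_{y-y'}f_{y'}\bar f_y)\quad\text{for }y,y'\in S,\ y-y'\in\Sigma.\tag{5.8}$$

We deduce that

$$\operatorname{Re}\prod_{j=1}^n\beta_{q_j}=\operatorname{Re}\prod_{j=1}^n\alpha_{q_j}\quad\text{if }q_j\in\Sigma,\ \sum_jq_j=0.\tag{5.9}$$

Suppose first that the partial sums $y_0=0,y_1,\dots,y_{n-1}$ are distinct, and take them as $S$. Put $f_{y_0}=1$ and $f_{y_j}=\alpha_{q_j}f_{y_{j-1}}$ for $1\le j<n$. On these $n-1$ edges the right side of (5.8) is $1$, so $g_{y_j}=\beta_{q_j}g_{y_{j-1}}$. On the closing edge, (5.8) is then (5.9).

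In general, $\Sigma$ is symmetric and unbounded. Choose $R_1,\dots,R_n\in\Sigma$ with large and rapidly increasing lengths, and use the sequence

$$R_1,\ q_1,\ R_2,\ q_2,\ \dots,\ R_n,\ q_n,\ -R_1,\ \dots,\ -R_n.$$

Its partial sums are distinct and both products are unchanged. This proves (5.9).

Let $\mathcal K$ be the group of finitely supported $m:\Sigma\to\mathbb Z$ with $\sum m_qq=0$. Consider its characters $\alpha(m)=\prod\alpha_q^{m_q}$ and $\beta(m)=\prod\beta_q^{m_q}$. By (5.9), $\mathcal K=\ker(\beta/\alpha)\cup\ker(\beta\alpha)$. A group is not a union of two proper subgroups. After replacing $w(x)$ by $w(-x)$ if necessary, we thus have $\beta=\alpha$ on $\mathcal K$.

Then $q\mapsto\beta_q/\alpha_q$ extends to a character of the subgroup generated by $\Sigma$, and hence to a character $e^{iq\cdot x_0}$ of $L$. Together with (5.5) and the equality of the means, this gives $w(x)=v(x+x_0)$. Proposition 5.1 is proved.

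## 6. Proofs of Theorems 2.1 and 2.2

For $q\in L\setminus0$, let $\nu(q)$ be the positive integer such that $q/\nu(q)$ is primitive. In the next two lemmas $S=\{0,a,b\}$, and $\varepsilon>0$ is fixed and small in terms of $S$.

**Lemma 6.1.** *There is $C$ such that for every large $N$ one can find $P\in L$ with $N/2\le|P|\le2N$ and $\big|P/|P|-\omega\big|\le\varepsilon$, for which each $p\in P+S$ is primitive and*

$$d_p(q)^{-1}\le C|q|^B,\qquad\nu(np-q)\le C(n+|q|)^B\qquad(n\ge1,\ q\in L\setminus\mathbb Rp).\tag{6.1}$$

We call the three lines $\mathbb Rp$, $p\in P+S$, the *packet lines*.

**Lemma 6.2.** *For each integer $r\ge s$ and each $R>0$ there is $\eta_0>0$ with the following property. Let $\|v\|_{L^2}\le R$, $|f|\le1$, $\sigma\le\eta_0$, $|P|\ge1/\eta_0$ and $\big|P/|P|-\omega\big|\le\varepsilon$. Suppose that each $p=P+y$, $y\in S$, is primitive and*

$$|\hat v(p)-\sigma f_y|^2+\sum_{n\ge2}n^{2r}|\hat v(np)|^2\le\eta_0^2\sigma^2.\tag{6.2}$$

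*Then (5.1) and (5.2) hold, and (5.3) holds whenever $np-q$ lies on a packet line.*

These lemmas are proved in Section 8.

To prove richness it suffices to consider countably many triples $(S,f,\varepsilon)$, with $f$ in a countable dense set and $\varepsilon=1/j$ small. We also use that $|np-q|\ge n|p|/2$ in (5.3).

*Proof of Theorem 2.1.* We may assume that $K$ is compact. Fix $(S,f,\varepsilon)$. By Baire's theorem and Proposition 5.1, it is enough to find a dense open set of $u$ such that every $v\in u+K$ has the required packet.

Let $u_0\in C^\infty$ and $m\in\mathbb N$. If $S=\{0,a,b\}$, take $P$ from Lemma 6.1. Otherwise take any $P\in L$ with $N/2\le|P|\le2N$. Put

$$\sigma=N^{-m-1},\qquad r=\max(s,m+4),\qquad u_N=2\sigma\operatorname{Re}\sum_{y\in S}f_ye^{i(P+y)\cdot x}.$$

Then $\|u_N\|_{C^m}\to0$ as $N\to\infty$.

Let $\|u-u_0-u_N\|_{H^r}<1$ and $v\in u+K$. Then $v=u_N+v_1$, where $\|v_1\|_{H^r}\le C$ uniformly in $N$ and $v$. Since $N^{-r}=o(\sigma)$, condition (5.1) holds for large $N$.

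For $S=\{0,a,b\}$ we have $\|v_1\|_{p,r}\le CN^{-r}$, so (6.2) holds as well. Off the packet lines the coefficients of $v$ and $v_1$ agree. There (4.3) gives

$$M(np-q)\le CN^{-r}=o(\sigma N^{-2}),$$

which implies (5.3) by (4.1). By Lemma 6.2 the packet is isolated.

Thus, for large $N$, an open neighbourhood of $u_0+u_N$ has the required property. Theorem 2.1 is proved.

*Proof of Theorem 2.2.* Put $\sigma=|P|^{-\mu}$. Along a sparse sequence of $P$, the events $\{|\xi_{P+y}-f_y|\le\varepsilon/2,\ y\in S\}$ are independent and have the same positive probability. Also $\hat v_0(P+y)=o(\sigma)$. By the Borel–Cantelli lemma, packets exist almost surely, for all $v_0$ at once. It remains to find isolated ones.

Let $r=\lfloor\mu\rfloor-1\ge s$, and for primitive $\delta$ put

$$X_\delta^2=\sum_{n\ge1}n^{2r-2\mu}|\xi_{n\delta}|^2.$$

For different lines these variables are independent and identically distributed. They have finite moments of all orders, and they are arbitrarily small with positive probability. In particular, almost surely $X_\delta\le C|\delta|$ for all $\delta$. Since $v_0$ is smooth and $\mu-r<2$, estimate (4.3) gives

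$$M(q')\le C\,\nu(q')^2\,|q'|^{-\mu}\big(X_\delta+|\delta|^{-1}\big),\qquad\delta=q'/\nu(q').\tag{6.3}$$

Fix $S=\{0,a,b\}$, $f$, $\varepsilon$, and take $P$ from Lemma 6.1. For rational $\eta>0$, let $\mathcal E_N$ be the event that the following hold for each $p=P+y$, $y\in S$:

1. $|\xi_p-f_y|^2+\sum_{n\ge2}n^{2r-2\mu}|\xi_{np}|^2\le\eta^2$.
2. $X_\delta\le\eta(n+|q|)$ whenever $n\ge1$, $q\in L\setminus\mathbb Rp$, $n+|q|\le N^{1/(2B)}$, and the line $\mathbb R\delta$ through $np-q$ is not a packet line.

By independence of the lines,

$$\mathbb P(\mathcal E_N)\ge c(\eta)\prod_{n\ge1,\ q\in L}\mathbb P\big(X_\delta\le\eta(n+|q|)\big)^3>0,$$

and this bound does not depend on $N$. By (6.1), the event involves only lines with $cN^{1/2}\le|\delta|\le CN^2$. The events are therefore independent along a sparse sequence of $N$. Almost surely they occur infinitely often, for all our countably many choices of $S,f,\varepsilon,\eta$.

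Fix such a sample and any $v_0$. The constants below may depend on both, but not on $\eta$ or $N$. For small $\eta$ and large $N$, condition 1 implies (6.2).

Suppose that $np-q$ in (5.3) is off the packet lines. By (6.1) and (6.3),

$$M(np-q)\,d_p(q)^{-2}\le C\sigma(n+|q|)^{4B}\big(X_\delta+|\delta|^{-1}\big).$$

If $n+|q|\le N^{1/(2B)}$, the right side is at most $C\sigma(\eta+N^{-1/2})(n+|q|)^{4B+1}$. Otherwise

$$X_\delta+|\delta|^{-1}\le CN(n+|q|)\le C(n+|q|)^{2B+1},$$

and the right side is at most $C\sigma N^{-1/(2B)}(n+|q|)^A$. In both cases (5.3) holds for small $\eta$ and large $N$.

By Lemma 6.2, $v$ is rich. Proposition 5.1 now gives Theorem 2.2.

## 7. Proofs of Lemmas 4.1 and 4.2

*Proof of Lemma 4.1 in cases (a), (b).* In case (b), formula (3.1) gives $\Theta_w=\Theta_v$. In case (a), all the $a_j(\gamma)$ agree. Since $a_1=-\langle v\rangle$, the means agree, and we subtract them.

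Replace $\gamma$ by $\gamma+n\gamma_1$ in (3.2), where $\gamma_1\in\Gamma$, and let $n\to\infty$. By the Riemann–Lebesgue lemma and dominated convergence, only the terms with all $q_j\cdot\gamma_1=0$ remain. The same holds for each Taylor coefficient. By iteration, our equalities pass to the potentials obtained by restricting $\hat v$ and $\hat w$ to any subspace $\Lambda$ spanned by vectors of $L$.

For $\Lambda=\mathbb Rp$, this shows that the Hill operators of $v_p$ and $w_p$ have the same heat coefficients in case (a), and the same spectra in case (b).

Now let $\Lambda$ be a lattice plane containing $p$. Choose $\gamma\in\Gamma$ orthogonal to $p$ but not to $\Lambda$. Then $(q\cdot\gamma)^2=c\,d_p(q)^2$ on $\Lambda$, with $c>0$. For $\theta\in2\pi\mathbb Z\setminus0$ we have

$$\int_0^1G(t)e^{i\theta t}dt=-\frac2{\theta^2},\qquad\int_0^1G(t)^2e^{i\theta t}dt=-\frac{24}{\theta^4}.$$

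Hence the terms $m=2,3,4$ of (3.2) give, for the restricted potential and all $n\ge1$,

$$a_4(n\gamma)=c_0+\frac1{n^2}\sum_{\substack{q_j\in L\cap\Lambda,\ q_1+q_2+q_3=0\\ q_3\in\mathbb Zp,\ q_1\notin\mathbb Zp}}\frac{q_1\cdot q_2}{(q_1\cdot\gamma)^2}\,\hat v(q_1)\hat v(q_2)\hat v(q_3)+\frac{c_1}{n^4},$$

where $c_0,c_1$ do not depend on $n$. The coefficient of $n^{-2}$ is therefore the same for $v$ and $w$. It equals $2/c$ times the part of (4.2) with $q\in\Lambda$. Summing over the planes through $p$ gives $J_p(w)=J_p(v)$.

*Proof of Lemma 4.1 in case (c).* Fix a primitive $p$ and write $\zeta=\zeta_p$. As in the coordinates of [No, Section 3.3], consider

$$k(t,z)=\frac p4+t\zeta+\frac{E-z}{4t}\,\bar\zeta,\qquad t,z\in\mathbb C,\quad|t|\to\infty,$$

with $z$ bounded. The symbol of the free part of $H(k)-E$ at $q\in L$ is

$$D_q=\Big|q+\frac p4\Big|^2-z+2t\,\zeta\cdot q+\frac{E-z}{2t}\,\bar\zeta\cdot q.$$

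We first choose $t$ in the annulus $T\le|t|\le2T$, with $T$ large. If $|q|>10T$, then $|D_q|\ge|q|^2/2$. For each other $q\notin\mathbb Zp$, exclude the disc of $t$ on which

$$\big||q+p/4|^2+2t\,\zeta\cdot q\big|\le2T^{1/3}.$$

Its radius is $T^{1/3}/d_p(q)$. The projection of $L$ to $p^\perp$ is a planar lattice, and each of its points has $O(T)$ preimages with $|q|\le10T$. The total area excluded is thus $O(T^{5/3}\log T)=o(T^2)$. Hence there is a sequence $t\to\infty$, independent of the potential, along which

$$|D_q|\ge c|t|^{1/3}\quad\text{for all }q\notin\mathbb Zp,\tag{7.1}$$

uniformly for bounded $z$.

Conjugate by $e^{ip\cdot x/4}$, and let $\Pi$ be the projection onto the modes with $q\in\mathbb Zp$. On its range, $h=-\Delta+v_p$ is a Hill operator with Floquet multiplier $i$. It is self-adjoint and has simple spectrum.

By (7.1), the Schur complement of $H(k)-E$ on this range is $h-z+O(|t|^{-1/3})$, with an error holomorphic in $z$. For large $t$ it is invertible away from the spectrum of $h$. Near an eigenvalue $z_0$, a second Schur complement reduces it to a scalar holomorphic function $z_0-z+o(1)$. By Rouché's theorem, there is exactly one $z(t)\to z_0$ with $k(t,z(t))\in F_E(v)$.

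Thus $F_E(v)$ determines the spectrum of $h$ and the numbers $z(t)$. In particular, the Hill operators of $v_p$ and $w_p$ are isospectral. Their means agree, and we subtract them, shifting $E$ accordingly.

We now compute the next term of $z(t)$. Let $h\varphi=z_0\varphi$ with $\langle|\varphi|^2\rangle=1$. Put

$$v'=v-v_p,\qquad\mathcal D=-2i\zeta\cdot\nabla,\qquad\chi=-\mathcal D^{-1}v',$$

where $\mathcal D^{-1}$ is the bounded inverse on $\ker\Pi$. Define

$$\psi=\varphi+\frac{\chi\varphi}{t}+\frac{\psi_2}{t^2},\qquad\psi_2=\tfrac12\chi^2\varphi+\mathcal D^{-1}\big(\varphi\Delta\chi+2\nabla\chi\cdot\nabla\varphi\big).$$

On substitution, the terms of order $t$, $1$ and $t^{-1}$ cancel, apart from $(z_0-z)\psi$. We obtain, in $L^2$,

$$(H(k)-E)\psi=(z_0-z)\psi+t^{-2}\Phi+O(|t|^{-3}),\tag{7.2}$$

$$\Phi=(-\Delta+v-z_0)\psi_2-\tfrac i2(E-z)\,\bar\zeta\cdot\nabla(\chi\varphi).$$

The function $\varphi$ depends only on $p\cdot x$, and $v'\chi^2=-\mathcal D(\chi^3)/3$. Integration by parts gives

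$$\langle\Phi\bar\varphi\rangle=\langle v'\psi_2\bar\varphi\rangle=\big\langle\chi\bar\varphi\,(\varphi\Delta\chi+2\nabla\chi\cdot\nabla\varphi)\big\rangle=-\big\langle(\nabla\chi\cdot\nabla\chi)|\varphi|^2\big\rangle.$$

The last equality uses that $\bar\varphi\nabla\varphi-\varphi\nabla\bar\varphi$ is constant.

At $z=z(t)$, take a unit null vector of $(H(k)-E)^*$. By (7.1), its component in $\ker\Pi$ tends to zero. Since $z_0$ is simple, this vector tends to $\varphi$ after a choice of phases. Pairing it with (7.2) gives

$$z(t)=z_0-t^{-2}\big\langle(\nabla\chi\cdot\nabla\chi)|\varphi|^2\big\rangle+o(|t|^{-2}).\tag{7.3}$$

So $F_E(v)$ determines this coefficient for every eigenpair $(z_j,\varphi_j)$ of $h$. As $\tau\to0$, the diagonal of the heat kernel of $h$ has the uniform expansion

$$\sum_je^{-\tau z_j}|\varphi_j|^2=c_p\,\tau^{-1/2}\big(1-\tau v_p+o(\tau)\big).$$

Hence $F_E(v)$ determines $\langle(\nabla\chi\cdot\nabla\chi)\,v_p\rangle$. Since $\hat\chi(q)=-\hat v(q)/(2\zeta\cdot q)$ for $q\notin\mathbb Zp$, this number equals $J_p(v)/2$. Lemma 4.1 is proved.

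*Proof of Lemma 4.2.* Subtract the common mean and write $v_p(x)=|p|^2Y(p\cdot x)$ and $w_p(x)=|p|^2\tilde Y(p\cdot x)$. We may assume $Y\in H^r$. By the preceding proof and Subsection 3.2, $\tilde Y\in H^r$ and $I_j(\tilde Y)=I_j(Y)$ for $j\le r$. The case $j=0$ is the equality in (4.3).

By the Gagliardo–Nirenberg inequalities, the mean of a monomial of degree $j$ in $P_r$ has modulus at most

$$C\|Y^{(r)}\|_2^{\theta}\,\|Y\|_2^{\,j-\theta},\qquad\theta=2-\frac{3(j-2)}{2r}<2.$$

The norm $\|Y\|_2$ is bounded uniformly in $p$. Young's inequality therefore gives

$$|\langle P_r(Y)\rangle|\le\tfrac12\|Y^{(r)}\|_2^2+C\|Y\|_2^2,$$

and likewise for $\tilde Y$. Thus $\|\tilde Y^{(r)}\|_2\le C\|Y^{(r)}\|_2$, which is the inequality in (4.3).

Finally,

$$I_1(Y)-I_0(Y)=2|p|^{-4}\sum_{n\ge2}(n^2-1)|\hat v(np)|^2+2\langle Y^3\rangle.$$

By (4.3), both $\langle Y^3\rangle$ and $\langle\tilde Y^3\rangle$ are $O(|p|^{-6}\|v\|_{p,1}^3)$. This gives (4.4). Lemma 4.2 is proved.

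## 8. Proofs of Lemmas 6.1 and 6.2

*Proof of Lemma 6.1.* Choose $P$ uniformly among the lattice points with $|P-N\omega|\le\varepsilon N/4$. A residue class modulo $mL$ has probability at most $C(m^{-d}+N^{-d})$. For fixed $m$, its probability tends to $m^{-d}$.

For each prime $\ell$, primitivity of the points of $P+S$ excludes at most three of the $\ell^d\ge4$ classes. The product $\pi_0=\prod_\ell(1-3\ell^{-d})$ is positive. Only primes $\ell\le CN$ matter, and those above $\ell_0$ exclude a set of probability at most $C/\ell_0$. Apply the Chinese remainder theorem to the primes up to a large fixed $\ell_0$. It follows that for large $N$ all three points are primitive with probability at least $\pi_0/2$.

Let $0<t\le1$. If $0<d_p(q)\le t$, then $t\ge c/N$ by (4.1), and $p$ lies within $CtN$ of $\mathbb Rq$. This has probability at most $C(t+N^{-1})^{d-1}\le C't$. Take $t=C_1^{-1}|q|^{-B}$ and sum over $q$. The first inequality in (6.1), with constant $C_1$, fails with probability $O(1/C_1)$.

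If $\nu(np-q)=m$, then $m\le CN(n+|q|)$, and $P$ lies in one class modulo $(m/\gcd(m,n))L$. This has probability at most $C(n+|q|)^dm^{-d}$. Summing over $m>C_1(n+|q|)^B$ gives at most $CC_1^{-1}(n+|q|)^{-d-2}$. The sum over $n$ and $q$ is again $O(1/C_1)$.

For large $C_1$, all the requirements hold with positive probability. Lemma 6.1 is proved.

*Proof of Lemma 6.2.* Take $\eta_0\le\varepsilon$, so that (5.1) holds. By (6.2), $\|v\|_{p,r}\le2\sigma$. Thus (4.3) gives $M(np)\le C\sigma n^{-r}$ for $n\ge1$, while (4.4) gives $M(np)\le C\eta_0^{1/2}\sigma$ for $n\ge2$. The geometric mean of these bounds is

$$M(np)\le C\eta_0^{1/4}\sigma\,n^{-r/2},\qquad n\ge2.\tag{8.1}$$

Since $r/2\ge A+3$, this implies (5.2) for small $\eta_0$.

Now let $np-q=n'p'$ in (5.3), where $p'\in P+S$ and $p'\ne p$.

If $n'=n$, then $n\ge2$, because the case $n=1$ is excepted in (5.3). Here $q=n(p-p')$, so $d_p(q)\ge c$ by the choice of $\omega$. Then (5.3) follows from (8.1).

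If $n'\ne n$, the identity $q=(n-n')p'+n(p-p')$ gives $n+|q|\ge c|P|$. By (4.1), the right side of (5.3) is at least $c\varepsilon\sigma|P|^{A-2}$. The left side is at most $C\sigma$. So (5.3) holds for small $\eta_0$. Lemma 6.2 is proved.

## References

[BKT] D. Bättig, H. Knörrer and E. Trubowitz, *A directional compactification of the complex Fermi surface*, Compositio Math. **79** (1991), 205–229.

[BFL] T. Brysiewicz, M. Faust and W. Liu, *A counterexample to Fermi isospectral rigidity for two dimensional discrete periodic Schrödinger operators*, arXiv:2603.11183.

[ERT1] G. Eskin, J. Ralston and E. Trubowitz, *On isospectral periodic potentials in $\mathbb R^n$*, Comm. Pure Appl. Math. **37** (1984), 647–676.

[ERT2] G. Eskin, J. Ralston and E. Trubowitz, *On isospectral periodic potentials in $\mathbb R^n$. II*, Comm. Pure Appl. Math. **37** (1984), 715–753.

[GKT] D. Gieseker, H. Knörrer and E. Trubowitz, *The Geometry of Algebraic Fermi Curves*, Academic Press, 1993.

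[GK] C. Gordon and T. Kappeler, *On isospectral potentials on tori*, Duke Math. J. **63** (1991), 217–233.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[KP] T. Kappeler and J. Pöschel, *KdV & KAM*, Springer, 2003.

[Ku] P. Kuchment, *An overview of periodic elliptic operators*, Bull. Amer. Math. Soc. **53** (2016), 343–414.

[Li] W. Liu, *Topics on Fermi varieties of discrete periodic Schrödinger operators*, arXiv:2111.01062.

[MO] V. A. Marchenko and I. V. Ostrovskii, *A characterization of the spectrum of Hill's operator*, Mat. Sb. **97** (1975), 540–606.

[MM] H. P. McKean and P. van Moerbeke, *The spectrum of Hill's equation*, Invent. Math. **30** (1975), 217–274.

[No] R. G. Novikov, *An effectivization of the global reconstruction in the Gel'fand–Calderon inverse problem in three dimensions*, arXiv preprint, October 2008.

[P] B. Post, *Solution of the X-ray "phase problem"*, Phys. Rev. Lett. **39** (1977), 760–763.

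[Ve] O. Veliev, *Multidimensional Periodic Schrödinger Operator: Perturbation Theory and Applications*, Springer, 2015.

[VN] A. P. Veselov and S. P. Novikov, *Finite-zone, two-dimensional, potential Schrödinger operators. Explicit formulas and evolution equations*, Soviet Math. Dokl. **30** (1984), 588–591.

[W] A. Waters, *Isospectral periodic torii in dimension 2*, Ann. Inst. H. Poincaré Anal. Non Linéaire **32** (2015), 1173–1188.
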